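# Generators for the homology of moduli spaces of rank two twisted sheaves on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using Hecke operators along an ample curve, we find generators for the pure homology of the moduli spaces of rank two sheaves, twisted by a nonzero Brauer class, on an arbitrary smooth complex projective surface. Up to an error of lower order in the degree, everything below the middle is spanned by tautological classes and the images of the Heisenberg creation operators.

## 1. Introduction

Let $X$ be a smooth complex projective surface. Li, Qin and Wang [LQW] proved that the cohomology ring of the Hilbert scheme $X^{[n]}$ is generated by tautological classes, with no hypothesis on $X$. In higher rank such generation is known on symplectic and Poisson surfaces [E-S, Bea, Mar] (see [D-H] for a recent result in the 2-Calabi–Yau setting). The proofs express the diagonal as a Chern class. They break down when $K_X$ is positive, because $\operatorname{Ext}^2(E,F)$ then survives off the diagonal.

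Much less is known on a general surface. J. Li [Li] computed the first two Betti numbers in rank two, and a conjecture of Coskun and Woolf [C-W] predicts each fixed Betti number when $c_2$ is large. The operators of Nakajima, Grojnowski and Lehn have been extended to higher rank [Ba1, Neg, MMSV], but these works do not give generators on a surface of general type.

In this paper we find generators in a range of degrees which reaches, asymptotically, the middle of the moduli space. We work with rank two sheaves twisted by a nonzero class $\alpha\in \operatorname{Br}(X)[2]$. They correspond to $SO(3)$-bundles whose $w_2$ is not algebraic. Such classes exist on every surface with $p_g>0$, and each is carried by a rank two sheaf [dJ]. Like ideal sheaves of points, these sheaves are automatically stable.

To state the result, fix a $\mu_2$-gerbe representing $\alpha$ and a line bundle $L$. Let $M_\Delta$ be the moduli space of torsion-free twisted sheaves of rank two with determinant $L$ and discriminant $\Delta=4c_2-c_1^2$. Its virtual dimension is
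$$d=d(\Delta)=\Delta-3\chi(\mathcal O_X).$$
For large $\Delta$ it is an irreducible local complete intersection of dimension $d$ [Lie], so its middle homological degree is $d$. It may be singular, and we use the pure homology $P_i=W_{-i}H_i$. This is the image of the homology of a resolution, and it is all of $H_i$ in the smooth case.

Let $\mathcal E$ be the universal sheaf. The *tautological subspace* $R_*(M_\Delta)\subset P_*(M_\Delta)$ consists of the classes
$$\tau\cap[M_\Delta]^{\rm vir},\qquad \tau\ \text{ a polynomial in the }\ \int_X \operatorname{ch}_k(\mathcal E)\,\gamma,\quad \gamma\in H^*(X). \tag{1.1}$$
Let $\mathfrak q_k$ be Baranovsky's creation operator, which takes subsheaves of colength $k$ at a fixed point of $X$ (Definition 2.4).

**Theorem 1.2.** *There is a constant $c$, depending only on $X$, the gerbe and $L$, such that for all $\Delta\ge1$ and $i<d-c\,\Delta^{2/3}$,*
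$$P_i(M_\Delta)=R_i(M_\Delta)+\sum_{k\ge1}\mathfrak q_k\,P_{i-4k+2}(M_{\Delta-4k}).$$

Thus $\bigoplus_\Delta P_*(M_\Delta)$ is generated under the creation operators by the tautological classes and the classes of degree at least $d-c\Delta^{2/3}$. The creation operators disappear on the Donaldson–Uhlenbeck space $\pi:M_\Delta\to U_\Delta$.

**Corollary 1.3.** (i) *For $i<d-c\Delta^{2/3}$ we have $P_i(U_\Delta)=\pi_*R_i(M_\Delta)$.*

(ii) *Suppose that $M_\Delta$ is unobstructed. For $j>d+c\Delta^{2/3}$, the group $IH^j(U_\Delta)$ is spanned by the projections of tautological classes. For $|j-d|>c\Delta^{2/3}$, its Hodge structure lies in the tensor category generated by $H^*(X)$.*

The theorem does not describe the band around the middle degree, and we do not claim that the exponent $2/3$ is optimal. The proof uses both the rank and the hypothesis $\alpha\ne0$.

The argument has two sources. The first is the diagonal method of [E-S, Bea, Mar]. Although it does not compute the diagonal here, it does compute the correspondence of modifications along an ample curve $C$, whose image is therefore tautological. We combine this with the cohomological Hall product of Kapranov and Vasserot [K-V], and with a stratification of sheaves on $2C$ modelled on that of Sala and Schiffmann [S-S]. The outcome is that almost all singularities of a sheaf along $C$ are accounted for by creation operators.

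The second source is the use of theta divisors and elementary modifications by J. Li [Li] and O'Grady [OG], together with the framed moduli spaces of [BMT]. From these we obtain a Lefschetz-type vanishing for the sheaves which are locally free along $C$.

Section 2 collects known results and defines the operators. Section 3 treats modifications along $C$ and $2C$. Section 4 treats the operators which create singularities on $C$, and Section 5 proves the vanishing. The main results are deduced in Section 6.

**Conventions.** Homology is Borel–Moore homology with rational coefficients. We do not distinguish a $\mu_2$-gerbe from its coarse space. Sheaves on $X$ are twisted unless they are called line bundles, and $K=K_X$. Constants, including those in $O(\cdot)$, do not depend on $\Delta$.

On a stack which is not of finite type, a class is a compatible system of classes on the open substacks of finite type. Statements about spanning are meant on each such substack. Between two given moduli spaces, an operator defined below depends on only one such substack.

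## 2. Twisted sheaves and Hecke operators

In this section we fix notation and recall the tools. For a variety or quotient stack $Y$, the group $H_i(Y)$ has weights $\ge -i$, and we put $P_i(Y)=W_{-i}H_i(Y)$. These subgroups are preserved by proper push-forward, by Gysin maps, and by Künneth components of Chern classes.

**Lemma 2.1.** (i) *For $Z\subset Y$ closed, $P_i(Z)\to P_i(Y)\to P_i(Y\setminus Z)\to0$ is exact.*

(ii) *A proper surjective representable morphism is surjective on $P_*$. The Künneth formula and homotopy invariance hold for $P_*$.*

(iii) *Let $f$ be a morphism from a variety $Y$ to a quotient stack of finite type. If the preimage in $Y$ of each $\mathbb C$-point has $P_i=0$ for $i<k$, then $P_i(Y)=0$ for $i<k$.*

*Proof.* Parts (i) and (ii) are standard consequences of [De1]. In (iii) we stratify the target by gerbes over varieties, and so assume that it is a variety $B$. For $b<k$, the stalks of $R^bf_!\mathbb Q$ have weights $<b$. Hence $H^a_c(B,R^bf_!\mathbb Q)$ has weights $<a+b$ [Sai]. The Leray spectral sequence shows that $H^i_c(Y)$ has weights $<i$ for $i<k$. ∎

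Fix an ample divisor $H$, a large multiple $A$ of $H$, and a smooth curve $C\in|2A|$ of genus $g\geq2$. We require that $C$ be very ample, that $H^{>0}(\mathcal O(C))=0$, and that $(A-K)\cdot H>0$. The last condition gives $C^2\ge g-1$. Tensoring by $\mathcal O(jA)$ identifies the moduli spaces for the determinants $L(-jC)$ and $L$, and we often leave this identification implicit.

The Brauer group of $jC$ is trivial, so twisted sheaves on it may be identified with ordinary ones. Since $C$ is divisible by two, we can arrange that $\deg E|_C=0$ for $E\in M_\Delta$.

There are no twisted sheaves of rank one on $X$. Therefore *every nonzero map between torsion-free sheaves of rank two is injective*.

**Theorem 2.2.** (i) ([H-S, Lie, Yos]) *The space $M_\Delta$ is projective, and is empty for $\Delta<0$. Its obstruction space at $E$ is dual to the trace-free part of $\operatorname{Hom}(E,E\otimes K)$.*

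(ii) ([E-L, Ba2]) *The scheme of length $k$ quotients of a rank two bundle supported at a point $p$ is irreducible of dimension $2k-1$. The stack $\mathcal P_k(p)$ of length $k$ sheaves supported at $p$ is irreducible of dimension $-1$.*

**Lemma 2.3.** *There is a morphism $\pi:M_\Delta\to U_\Delta$ onto a projective scheme with the following properties.*

(i) *Two sheaves lie in the same fibre if and only if they have the same double dual and the same $0$-cycle $[E^{\vee\vee}/E]$.*

(ii) *For a line bundle $W$ of degree $g-1$ on $C$, the locus where $H^*(E|_C\otimes W)=0$ is the preimage of an affine open set.*

(iii) *$\dim M_\Delta\times_{U_\Delta}M_\Delta\le d+h^0(2K)$.*

*Proof.* Fix a twisted bundle $E_0$ of rank two. The ordinary bundle $E^{\vee\vee}\otimes E_0^\vee$ is polystable, as one sees on a finite Galois cover splitting $\alpha$ [H-L, §3.2]. By the Krull–Schmidt theorem it determines $E^{\vee\vee}$ up to finitely many choices.

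The family $\mathcal E\otimes E_0^\vee$ gives a morphism to the Donaldson–Uhlenbeck space of [H-L, §8.2], whose points are distinguished by the polystable double dual and the $0$-cycle. Let $\pi$ be its Stein factorization. Punctual Quot schemes are connected, so (i) follows.

The locus in (ii) is where the canonical section of $\det R\Gamma(E|_C\otimes W)^{-1}$ is nonzero. By Grothendieck–Riemann–Roch, a positive power of this line bundle is a positive power of the determinant bundle defining $\pi$. This proves (ii).

The determinant map $\operatorname{Hom}(E,E\otimes K)\to H^0(2K)$ vanishes only at $0$. So the obstruction spaces have dimension at most $h=h^0(2K)$, and $\dim M_\Delta\le d+h$. Consider the part of the fibre product where the $0$-cycle has degree $k$ and $s$ distinct points. Its dimension is at most $(d-4k+h)+2s+2(2k-s)=d+h$. ∎

A quasi-smooth morphism $q$ of derived stacks has a virtual pull-back $q^!$. It is functorial, and is compatible with base change and proper push-forward [Kha, K-V]. The main example is the total space of a perfect complex of amplitude $[-1,1]$.

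Let $\mathcal T_j$ be the reduced stack of torsion sheaves on $X$ whose divisor is $jC$. Thus $\mathcal T_0$ is the stack of $0$-dimensional sheaves. For $j\geq1$, let $\mathcal T_j^{\circ}\subset\mathcal T_j$ be the open substack of pure sheaves. The smooth stack $\mathrm{Coh}_j(C)$ of rank $j$ sheaves on $C$ is closed in $\mathcal T_j$.

**Definition 2.4.** Each of the following is defined as $p_*q^!$ of an exterior product.

(i) For $\beta\in P_*(\mathcal T_i)$ and $\beta'\in P_*(\mathcal T_j)$, define $\beta*\beta'\in P_*(\mathcal T_{i+j})$ from the stack of sequences $0\to Q'\to\mathcal Q\to Q\to0$. Here $q=(Q,Q')$ and $p=\mathcal Q$.

(ii) For $\beta\in P_*(\mathcal T_j)$ and $z\in P_*(M_{\Delta'})$, define $\mathfrak e(\beta)z$ from the stack of sequences $0\to G(-jA)\to E\to Q\to0$ with $E$ torsion-free. Here $q=(Q,G)$ and $p=E$.

(iii) For $\gamma\in P_*(\mathcal T_0)$, define $\mathfrak q(\gamma)z$ from the stack of sequences $0\to E\to E'\to T\to0$. Here $q=(T,E')$ and $p=E$. Put $\mathfrak q_k=\mathfrak q([\mathcal P_k(p)])$.

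In each case $p$ is proper. The source of $q$ is open in the total space of $R\operatorname{Hom}(Q,Q')[1]$, $R\operatorname{Hom}(Q,G(-jA))[1]$ or $R\operatorname{Hom}(E',T)$ respectively. The operator $\mathfrak q_k$ does not depend on the point, since the point can be moved in a connected family.

Up to Koszul signs,
$$\mathfrak e(\beta*\beta')=\mathfrak e(\beta)\mathfrak e(\beta'),\qquad \mathfrak q(\gamma*\gamma')=\mathfrak q(\gamma')\mathfrak q(\gamma). \tag{2.5}$$
Indeed, as in [K-V], base change shows that both sides are computed on the derived stack of two-step filtrations.

Finally, let $r:\mathbb P(\mathcal K)\to Y$ be the derived space of lines in a complex $\mathcal K=[\mathcal K^0\to\mathcal K^1]$, with hyperplane class $\zeta$. It is cut out of $\mathbb P(\mathcal K^0)$ by a section of $\mathcal K^1(1)$. Therefore
$$r_*(\zeta^m\cap r^!y)=c_{m+1-\operatorname{rk}\mathcal K}(-\mathcal K)\cap y. \tag{2.6}$$

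## 3. The Hecke operators along $C$ and $2C$

In this section we prove that modifications along $C$ produce only tautological classes. We then determine what is left of the modifications along $2C$.

**Lemma 3.1.** *The kernel of $P_*(\mathcal T_j)\to P_*(\mathcal T_j^\circ)$ is spanned by products $\beta*\gamma$, where $\gamma\in P_*(\mathcal T_0)$ has positive length.*

*Proof.* Consider the stratum where the maximal $0$-dimensional subsheaf $T$ has length $k>0$. It is the stack of extensions of a pure sheaf $Q$ by $T$. Since $\operatorname{Ext}^2(Q,T)=\operatorname{Hom}(T,Q\otimes K)^*=0$, it is a vector bundle stack over the stack of pairs $(Q,T)$. Its pure homology is therefore spanned by pull-backs of classes $\beta^\circ\boxtimes\gamma$.

Extend $\beta^\circ$ to $\beta\in P_*(\mathcal T_j)$. Then $\beta*\gamma$ is supported where the length is at least $k$, and it restricts to the given class on the stratum. Now use Lemma 2.1 (i) and induction on $k$. ∎

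**Proposition 3.2.** *For every $\beta\in P_*(\mathcal T_1)$, the image of $\mathfrak e(\beta)$ is tautological.*

*Proof.* Fix the target $M=M_\Delta$, and use induction on the discriminant of the source $M'$. If $\gamma\in P_*(\mathcal T_0)$ has positive length, then $\mathfrak e(\gamma)$ lowers the discriminant. By Lemma 3.1 and (2.5), the assertion thus holds for classes which vanish on $\mathcal T_1^\circ$. So it suffices to treat one extension of each class on $\mathcal T_1^\circ$.

The stack $\mathcal T_1^\circ$ is the Picard stack of $C$. Each component has cohomology $\Lambda^*H^1(C)\otimes\mathbb Q[x]$, where
$$x=\frac1{C\cdot H}\int_X\operatorname{ch}_2(Q)\,H. \tag{3.3}$$
Write $H^1(C)=H^1(X)\oplus H^1_{\rm van}$. The monodromy of the smooth curves in $|C|$ is Zariski dense in $Sp(H^1_{\rm van})$ [De2, 4.4.1]. Hence the invariant part of $\Lambda^*H^1(C)$ is generated by $H^1(X)$ and the theta class. By Grothendieck–Riemann–Roch for $C\subset X$, these are polynomials in the classes $\int_X\operatorname{ch}_k(Q)\gamma$.

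Suppose first that $\xi\in\Lambda^*H^1(C)$ lies in a nontrivial irreducible summand. Pull it back to $\mathrm{Coh}_1(C)$ by the determinant. The class $\mathfrak e(x^m\xi\cap[\mathrm{Coh}_1(C)])z$ can be formed over the family of smooth curves, so it is locally constant in $(C,\xi)$. It is therefore a monodromy-invariant linear function of $\xi$, and must vanish.

For the invariant classes we use the following.

**Claim.** *There is a class $\beta_0\in P_*(\mathcal T_1)$ which restricts to a nonzero multiple of the fundamental class on each component of $\mathcal T_1^\circ$, and such that $\mathfrak e(\tau\cap\beta_0)$ has tautological image for every polynomial $\tau$ in the classes $\int_X\operatorname{ch}_k(Q)\gamma$.*

Let $\mathbf T$ be the derived stack of torsion sheaves $Q$ with smooth divisor and with an isomorphism $\det Q\cong\mathcal O(C)$. No nonzero section of $K$ annihilates such a sheaf. Dually, the trace $\operatorname{Ext}^2(Q,Q)\to H^2(\mathcal O_X)$ is onto. So $\mathbf T$ is quasi-smooth, of virtual dimension
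$$C^2+\chi(\mathcal O_X)=h^0(\mathcal O(C))+g-1.$$
The canonical section of $\det Q$ maps the underlying stack to $H^0(\mathcal O(C))$. The reduced fibre over an equation $s$ of $C$ is $\mathcal T_1$. Put $\beta_0=s^![\mathbf T]^{\rm vir}$. Along the pure sheaves, both $\mathbf T$ and this fibre have the expected dimension. This proves the first assertion.

On $M'\times M$ consider $\mathcal K=R\operatorname{Hom}(G(-A),E)$. Its $\operatorname{Ext}^2$ is dual to $\operatorname{Hom}(E,G(K-A))=0$, so it has amplitude $[0,1]$. Let $\mathbf H$ be the complement of the zero section in its total space, formed over the derived moduli spaces. Every point $\varphi$ of $\mathbf H$ is an injective map. The open part where $\det\varphi$ defines a smooth curve is therefore the derived stack of torsion-free extensions over $\mathbf T\times M'$.

We compute the virtual pull-back from $M'$ to this open part in two ways, through $\mathbf T\times M'$ and through $M'\times M$. It follows that $\mathfrak e(\tau\cap\beta_0)z$ is obtained by pulling $z\boxtimes[M]^{\rm vir}$ back to $\mathbf H$, applying $s^!$ and $\tau$, and pushing forward to $M$. Here $\operatorname{ch}Q=\operatorname{ch}E-\operatorname{ch}G(-A)$, so $\tau$ comes from $M'\times M$.

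The fibre $\{\det\varphi=s\}$ is an étale double cover of a fibre of $\det:\mathbb P(\mathcal K)\to|C|$. This map pulls the hyperplane class back to $2\zeta$. By (2.6), the result is a multiple of
$$\operatorname{pr}_{M*}\bigl(\tau\, c_m(-\mathcal K)\cap(z\boxtimes[M]^{\rm vir})\bigr)$$
for some $m$. By Grothendieck–Riemann–Roch, $\tau\,c_m(-\mathcal K)$ is a sum of exterior products of polynomials of the form (1.1). This proves the Claim and the proposition. ∎

Define $x$ on $\mathcal T_2$ by (3.3). On $\mathrm{Coh}_2(C)$ it equals $c_1(V_p)$, where $V$ is the universal sheaf and $V_p$ is its derived fibre at any $p\in C$. By an *insertion* we mean a homogeneous polynomial in the Künneth components of $\operatorname{ch}V$ on $\mathrm{Coh}_2(C)\times C$. Insertions span the cohomology of the stack $\mathrm{Bun}_2(C)$ of rank two bundles [A-B].

**Proposition 3.4.** *There is a constant $N$ such that $P_*(\mathcal T_2^\circ)$ is spanned by the restrictions of*

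(a) *the products $\beta*\beta'$ with $\beta,\beta'\in P_*(\mathcal T_1)$, and*

(b) *the classes $x^m\tau\cap[\mathrm{Coh}_2(C)]$, where $m\ge0$ and $\tau$ is an insertion of degree at most $N$.*

*Proof.* The class $x$ is additive in exact sequences, so the classes (a) span a $\mathbb Q[x]$-submodule. Up to tensoring by $\mathcal O(H)$ there are only finitely many numerical classes of sheaves in $\mathcal T_2$, and we fix one. We must show that the quotient by (a) is generated over $\mathbb Q[x]$ by finitely many classes supported on $\mathrm{Bun}_2(C)$.

For $b\ge0$ of the appropriate parity, let $\mathcal F_b$ be the stack of sequences
$$0\to Q'\to\mathcal Q\to Q\to0,\qquad \mathcal Q\in\mathcal T_2^\circ,\quad Q,Q'\in\mathcal T_1,\quad \deg Q'-\deg Q+C^2=b.$$
Its image $\Sigma_b\subset\mathcal T_2^\circ$ is closed and contains $\Sigma_{b+2}$. An open substack of finite type meets only finitely many $\Sigma_b$.

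Suppose that $\mathcal Q\in\mathcal T^\circ_2$ is not an $\mathcal O_C$-module, and let $Q'$ be the kernel of multiplication by the equation of $C$. This multiplication gives a nonzero map $Q(-C)\to Q'$, so $\mathcal Q$ lies in some $\Sigma_b$. Every non-stable bundle on $C$ does too. The complement of the $\Sigma_b$ therefore consists of stable bundles. It is a $\mathbb G_m$-gerbe over a variety, and $x$ has nonzero weight on it. So its pure homology is finitely generated over $\mathbb Q[x]$.

Over $\Sigma_b\setminus\Sigma_{b+2}$, both $Q$ and $Q'$ are line bundles on $C$. Let $\mathcal F_b^\circ\subset\mathcal F_b$ be the open substack where this holds, and let $\mathcal B$ be the stack of such pairs $(Q,Q')$. By Lemma 2.1, it suffices to prove two statements about the quotient of $P_*(\mathcal F_b^\circ)$ by the virtual pull-backs from $\mathcal B$:

- it is generated over $\mathbb Q[x]$ by finitely many classes supported where $\mathcal Q$ is an $\mathcal O_C$-module;
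- it vanishes for $b>2g-2$.

Put $\Lambda=Q^\vee\otimes Q'(C)$, a line bundle of degree $b$. There is a triangle
$$R\Gamma(C,Q^\vee\otimes Q')[1]\to R\operatorname{Hom}_X(Q,Q')[1]\to R\Gamma(C,\Lambda).$$
It makes $\mathcal F_b^\circ$ a torsor under a vector bundle stack over the total space $\mathcal V$ of $R\Gamma(C,\Lambda)$. The $\mathcal O_C$-modules form the preimage of the zero section. So we may replace $\mathcal F_b^\circ$ by $\mathcal V$.

The complement of the zero section is the product of a Picard stack with $\operatorname{Sym}^bC$. It is smooth of the expected dimension, and by [Mac] its cohomology is pulled back from $\mathcal B$. Thus $P_*(\mathcal V)$ is spanned by virtual pull-backs and by classes on the zero section $\iota$.

Write $R\Gamma(C,\Lambda)=[\mathcal K^0\to\mathcal K^1]$, where $\mathcal K^1$ is a sum of fibres of $\Lambda$ at fixed points. For $b>2g-2$ we take $\mathcal K^1=0$. Since $\mathcal V$ is cut out of $\mathcal K^0$ by a section of $\mathcal K^1$,
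$$\iota_*\bigl(e(\mathcal K^1)\cap y\bigr)=q^!\bigl(e(\mathcal K^0)\cap y\bigr),\qquad y\in H_*(\mathcal B).$$
So the quotient in question is a quotient of $H^*(\mathcal B)/(e(\mathcal K^1))$. Here $e(\mathcal K^1)$ is a power of $x_{Q'}-x_Q$, while $x=x_Q+x_{Q'}$. This ring is therefore finite over $\mathbb Q[x]$, and it is zero for $b>2g-2$. ∎

## 4. The operators $\Gamma_t(\tau)$

In this section we study the operators which create singularities on $C$. We show that a bounded set of insertions suffices, modulo tautological classes and creation operators.

Let $t(E)$ be the length of the torsion of $E|_C$. It is upper semicontinuous, and it vanishes exactly when $E$ is locally free along $C$. Define subspaces of $P_*(M_\Delta)$ by
$$\mathbb F_t=\text{image of }P_*(\{t(E)\ge t\}),\qquad \mathbb D=\sum_{k\ge1}\operatorname{im}\mathfrak q_k.$$

**Definition 4.1.** For $t\ge1$, let $q:\mathcal Z_t\to M_{\Delta-4t}$ be the derived Quot scheme of sequences on $C$
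$$0\to V\to E'|_C\to T\to0,\qquad \operatorname{length}T=t.$$
Let $p:\mathcal Z_t\to M_\Delta$ send such a sequence to $E=\ker(E'\to T)$. For an insertion $\tau$, put
$$\Gamma_t(\tau)z=p_*(\tau\cap q^!z).$$

The map $q$ is quasi-smooth of virtual relative dimension $2t$. So $\Gamma_t(\tau)$ raises the homological degree by $4t-\deg\tau$.

We can describe $\mathcal Z_t$ by the injection $V\to E'|_C$ or by the surjection $E'|_C\to T$. Moreover,
$$R\operatorname{Hom}_C(V,E'|_C)=R\operatorname{Hom}_X(V,E'(-C))[1],\qquad R\operatorname{Hom}_C(E'|_C,T)=R\operatorname{Hom}_X(E',T).$$
The two descriptions give
$$\Gamma_t(\tau)z=\mathfrak e\bigl(\tau\cap[\mathrm{Coh}_2(C)]\bigr)z=\sum\pm\,\mathfrak q\bigl(\tau'\cap[\mathrm{Coh}_0(C)]\bigr)(\tau''\cap z). \tag{4.2}$$
Here we use the components of degree $-t$ and length $t$. The expansion $\tau=\sum\tau'\tau''$ comes from $\operatorname{ch}V=\operatorname{ch}E'|_C-\operatorname{ch}T$, with $\tau'$ depending on $T$ and $\tau''$ on $E'|_C$.

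**Lemma 4.3.** (i) *$\mathbb F_t=\mathbb F_{t+1}+\sum_\tau\operatorname{im}\Gamma_t(\tau)$.*

(ii) *$\Gamma_t(\tau)\mathbb F_{t+1}\subset\mathbb F_{t+1}$, and $\Gamma_t(\tau)\mathbb F_t\subset\Gamma_t(1)\mathbb F_t+\mathbb F_{t+1}$.*

*Proof.* On $\mathcal Z_t$ there is a sequence $0\to T(-C)\to E|_C\to V\to0$. So $p$ maps onto $\{t(E)\ge t\}$, and the preimage of $\{t(E)=t\}$ is the open set $\mathcal Z^\circ$ where $V$ is locally free. On $\mathcal Z^\circ$ the map $q$ is smooth, since $\operatorname{Ext}^1_C(V,T)=0$.

Restrict to the stratum $t(E')=t'$. Let $T'$ be the torsion of $E'|_C$, and $V'$ the quotient by $T'$. If $t'>t$, then $\mathcal Z^\circ$ is empty over this stratum. Otherwise it is a torsor under the vector bundle $\operatorname{Hom}(V,T')$, over the relative Quot scheme of subsheaves $V\subset V'$ of colength $t-t'$.

This Quot scheme is smooth and projective over the stratum. In the square of a fibre, the diagonal is the zero scheme of a regular section of the bundle $\operatorname{Hom}(V_1,V'/V_2)$. So insertions span the cohomology of each fibre. By Leray–Hirsch, the pure homology of $\mathcal Z^\circ$ over the stratum is spanned by the classes $\tau\cap q^!z$. When $t'=t$, the fibre of the Quot scheme is a point and $\tau=1$ suffices. Both assertions now follow from Lemma 2.1. ∎

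**Lemma 4.4.** *The operator $\Gamma_t(\tau)$ preserves $R_*$ and $\mathbb D$.*

*Proof.* Define $\mathfrak q_k$ by a point off $C$. Then it commutes with each factor in the last expression of (4.2). This proves the assertion for $\mathbb D$.

Over $M_\Delta$, the scheme $\mathcal Z_t$ parametrizes length $t$ subsheaves $T\subset E(C)|_C$. So $p$ is quasi-smooth, and
$$q^![M_{\Delta-4t}]^{\rm vir}=p^![M_\Delta]^{\rm vir}.$$
The stack of full flags of $T$ is smooth, and is proper and generically finite of degree $t!$ over $\mathrm{Coh}_0(C)$. Up to the factor $t!$, we may thus compute on the space of chains
$$E=E_0\subset E_1\subset\dots\subset E_t\subset E(C).$$
Each step chooses a point $y\in C$ and a line in $R\operatorname{Hom}_C(\mathcal O_y,E(C)/E_i)$.

Push forward step by step, using (2.6). On $M_\Delta\times C^t$ we obtain a polynomial in the classes occurring in (1.1), the restrictions of $\operatorname{ch}\mathcal E$ to the copies of $C$, and classes from $C^t$. Its integral over $C^t$ is tautological. ∎

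**Lemma 4.5.** *If $m>\deg\tau$, then $\operatorname{im}\Gamma_t(x^m\tau)\subset\mathbb D$.*

*Proof.* The determinant of $E'$ is fixed, so on $\mathcal Z_t$ we have $-x=c_1(T_p)$. This is the class of the divisor $\{p\in\operatorname{Supp}T\}$.

Choose distinct points $p_1,\dots,p_m\in C$. Let $\Sigma\subset\mathcal T_0$ be the closed substack of sheaves whose support lies in $C$ and contains every $p_a$. By (4.2), it suffices to prove that $\operatorname{im}\mathfrak q(\gamma)\subset\mathbb D$ for every $\gamma\in P_i(\Sigma)$ with $i\ge-2m-\deg\tau$.

Stratify $\Sigma$ by the lengths $k_a\ge1$ at the points $p_a$. A stratum has the form
$$\mathcal P_{k_1}(p_1)\times\dots\times\mathcal P_{k_m}(p_m)\times\mathcal S,$$
where $\mathcal S$ parametrizes sheaves supported on the rest of $C$. By Theorem 2.2 (ii), the homology of each punctual factor lies in degrees $\le-2$, and that of $\mathcal S$ lies in degrees $\le0$. Since $i>-3m$, every Künneth term of degree $i$ has a punctual factor of degree $-2$. This factor is a multiple of $[\mathcal P_{k_a}(p_a)]$.

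Extend the class on $\mathcal S$ to the closure of $\mathcal S$. Then form the product $*$ of all the factors, with $[\mathcal P_{k_a}(p_a)]$ on the right. The product is supported where the lengths are at least $k_1,\dots,k_m$. It restricts to the given term on the stratum, since sheaves with disjoint supports have no extensions. By (2.5), its operator has image in $\operatorname{im}\mathfrak q_{k_a}$. Induction over the strata finishes the proof. ∎

**Proposition 4.6.** *For every insertion $\tau$ and every $z$, the class $\Gamma_t(\tau)z$ is congruent modulo $R_*+\mathbb D+\mathbb F_{t+1}$ to a sum of classes $\Gamma_t(\tau_0)z$ with $\deg\tau_0\le3N$.*

*Proof.* Let $\beta\in P_*(\mathcal T_2)$ lie on the component for which $\mathfrak e(\beta)$ goes from $M_{\Delta-4t}$ to $M_\Delta$. By Proposition 3.4 and Lemma 3.1, $\beta$ is a sum of three kinds of classes: those of type (a), those of type (b), and products $\beta'*\gamma$ with $\gamma$ of positive length.

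Classes of type (a) give tautological images, by (2.5) and Proposition 3.2. Classes of type (b) give $\Gamma_t(x^m\tau_1)z\in\mathbb F_t$, with $\deg\tau_1\le N$. The remaining classes give $\mathfrak e(\beta')z'$, where $z'$ lies on $M_{\Delta-4t'}$ and $t'>t$.

Descending induction on $t$ shows that $\mathfrak e(\beta)z\in R_*+\mathbb F_t$. Hence the terms of the third kind lie in $R_*+\mathbb F_{t+1}$. Now take $\beta=\tau\cap[\mathrm{Coh}_2(C)]$, and discard the terms with $m>N$ by Lemma 4.5. ∎

## 5. The sheaves which are locally free along $C$

Let $M^C_\Delta=\{t(E)=0\}$. In this section we show that its pure homology vanishes almost up to the middle degree.

For a rank two bundle $V$ of degree zero on $C$, let $e(V)$ be the largest degree of a line subbundle. For a bundle $V_D$ on $D=jC$, let $M_\Delta(V_D)\subset M_\Delta^C$ be the locally closed set where $E|_D\cong V_D$. Throughout this section spaces carry their reduced structure, and isomorphisms respect determinants.

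Let $f:Y\to B$ be proper with connected fibres, and let $F$ be a fibre. Define $\delta(Y,F)$ to be the largest $k$ such that $Rf_*\mathbb Q\in{}^pD^{\ge k}$ near $f(F)$. By Stein factorization, this depends only on the analytic germ of $Y$ along $F$, and every holomorphic function on that germ may be assumed to come from $B$. We use four standard facts [BBD].

- **(P1)** If $Y$ is smooth of dimension $n$, then $\delta\ge 2n-\dim Y\times_BY$.
- **(P2)** Passing to the zero set of $b$ holomorphic functions vanishing on $F$ lowers $\delta$ by at most $b$.
- **(P3)** Taking the product with a smooth germ of dimension $a$ raises $\delta$ by $a$.
- **(P4)** If $B$ is affine and $\delta\ge k$ along every fibre, then $H_i(Y)=0$ for $i<k$. This is Artin vanishing.

**Lemma 5.1.** *Let $F\subset M_\Delta^C$ be a fibre of $\pi$, and let $D=jC$. Near $F$, the family $E|_D$ is induced from a miniversal deformation by a holomorphic map sending $F$ to the origin.*

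*Proof.* Let $E_0$ be the common double dual of the sheaves in $F$. For a large multiple $D'\supset D$ of $C$ we have $H^1(\mathcal End(E_0)(-D'))=0$, so $E_0|_{D'}$ is simple. Restriction maps a neighbourhood of $F$ to the moduli space of simple bundles on $D'$, and it sends $F$ to a point. Near that point there is a universal family. Restrict this family to $D$ and use versality. ∎

**Lemma 5.2.** *Let $\ell\geq1$, and let $F\subset M_\Delta^C$ be a fibre of $\pi$ on which $e(E|_C)\le\ell$. Then $\delta(M_\Delta,F)\ge d-O(\ell)$.*

*Proof.* Let $V$ be the common restriction to $C$. Choose a surjection $V\to S$ onto a line bundle of degree $\ell+c_1$, where $c_1$ is a large constant. Call its kernel $Q$.

Let $Y$ be the space of pairs $(E,\,E|_C\twoheadrightarrow S)$, with the surjection taken up to scalars. By Lemma 5.1, near the chosen lift of $F$ it is the product of $M_\Delta$ with a smooth germ of dimension $O(\ell)$.

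The sheaf $G=\ker(E\to S)(A)$ has discriminant $\Delta'=\Delta+4\deg S-C^2$, and there is a sequence
$$0\to S(-A)\to G|_C\to Q(A)\to0.$$
The modification is reversible, and it carries $F$ onto a fibre $F'\subset M_{\Delta'}$. Near $F'$ it identifies $Y$ with the locus where $\operatorname{Hom}(S(-A),G|_C)\ne0$. On $F'$ this Hom is one-dimensional, and the corresponding $\operatorname{Ext}^1$ has dimension $O(\ell)$. By Lemma 5.1, the locus is cut out by $O(\ell)$ functions.

We claim that $M_{\Delta'}$ is unobstructed along $F'$. Let $\varphi:G\to G\otimes K$ be trace-free. For degree reasons it preserves $S(-A)$. It therefore induces a map $E\to E\otimes K$ whose restriction to $C$ preserves $Q$, with some eigenvalue $\eta\in H^0(K|_C)$.

The map $\varphi|_C-\eta$ factors through $S\to V\otimes K$, and this vanishes for degree reasons. Since $\varphi$ is trace-free, $\varphi|_C=0$. Thus $\varphi\in\operatorname{Hom}(E,E(K-C))=0$, as claimed.

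The lemma now follows from (P1)–(P3) and Lemma 2.3 (iii). ∎

**Lemma 5.3.** *If $\ell\geq1$ and $e(V)\le\ell$, then $P_i(M_\Delta(V))=0$ for $i<d-O(\ell^2)$.*

*Proof.* Choose $j=O(\ell)$ with $jC^2/2\ge\ell+2g$, and put $D=jC$. By Lemma 2.1 (iii), it suffices to treat $M_\Delta(V_D)$ for each extension $V_D$ of $V$ to $D$. Filtering $\mathcal O_D$ shows that $h^0$ and $h^1$ of $\mathcal End(V_D)$ are $O(\ell^2)$.

Let $Q$ be a general line bundle of degree $-jC^2/2$ on $C$. Since $Q^\vee\otimes V$ is globally generated, $Q$ is a subbundle of $V$. Call the quotient $S$. For $0<i<j$, the obstruction to extending this subbundle from $iC$ to $(i+1)C$ lies in $H^1(Q^\vee\otimes S(-iC))$. This is the $H^1$ of a general line bundle of degree $(j-i)C^2\ge g-1$, so it vanishes. We obtain a sequence of bundles
$$0\to Q_D\to V_D\to S_D\to0. \tag{5.4}$$

**Claim.** *The space $Y$ of pairs $(E,\,E|_D\cong V_D)$ is proper over an affine variety, with fibres which map bijectively to fibres of $\pi$.*

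The line bundles $S(-jA)$ and $Q(jA)$ have degree zero, and by generality they are not isomorphic. Choose $W$ of degree $g-1$ such that neither has cohomology after tensoring with $W$. For a point of $Y$, put $G=\ker(E\to S_D)(jA)$. Then $G|_D$ is an extension of $Q_D(jA)$ by $S_D(-jA)$. So $G$ lies in the open set $M_W$ given by Lemma 2.3 (ii).

For every $G\in M_W$, the restriction $G|_C$ is a semistable bundle. It follows that $\operatorname{Hom}(S_D(-jA),G|_D)$ injects into $\operatorname{Hom}(S(-jA),G|_C)$. This space has dimension at most one, and its nonzero elements are subbundles.

The pairs $(G,\iota)$, with $\iota:S_D(-jA)\to G|_D$ nonzero, therefore form a $\mathbb G_m$-torsor $Z$ over a closed union of fibres of $M_W$. By Lemma 5.1, this torsor is trivial near each fibre. So it descends to the affine Stein factorization, and $Z$ is proper over an affine variety.

Reversing the modification, a point of $Z$ gives a sheaf $E\in M^C_\Delta$ with a surjection $E|_D\to S_D$. The determinant identifies the kernel with $Q_D$. The extension class is thus a morphism $Z\to\operatorname{Ext}^1_D(S_D,Q_D)$. Since $\operatorname{Hom}(S_D,Q_D)=0$, its fibre over the class of (5.4) is $Y$. This proves the Claim.

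Let $Y\to B$ be the Stein factorization, with $B$ affine. The space $Y$ is a torsor over $M_\Delta(V_D)$ under $\mathsf G=\operatorname{Aut}(V_D)/\pm1$. This group acts freely on $B$, because each fibre maps injectively to $M_\Delta$. Let $\mathsf L\subset\mathsf G$ be a Levi subgroup. Then $Y/\mathsf L$ is proper over the affine variety $B/\mathsf L$. It is also a bundle over $M_\Delta(V_D)$, whose fibre is an affine space of dimension $O(\ell^2)$.

By Lemma 5.1, near each fibre of $\pi$ this bundle is trivial, and $M_\Delta(V_D)$ is cut out of $M_\Delta$ by $O(\ell^2)$ functions. Lemma 5.2 and (P2)–(P4) give $H_i(Y/\mathsf L)=0$ for $i<d-O(\ell^2)$. By homotopy invariance the same holds for $M_\Delta(V_D)$, with a larger constant. ∎

**Proposition 5.5.** *There is a constant $c_0$ such that $P_i(M^C_\Delta)=0$ for $i<d-c_0(\Delta+1)^{2/3}$.*

*Proof.* Fix $\ell\ge g$, and let $c_2\ell^2$ be the bound of Lemma 5.3. We prove by induction on $\Delta$ that, for every $V$,
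$$P_i(M_\Delta(V))=0\qquad\text{for}\quad i<d-c_2\ell^2-g\Delta/\ell. \tag{5.6}$$
We may assume that $e=e(V)>\ell$. Then $V$ splits, and it is determined by its quotient line bundle $Q$ of degree $-e$.

The sheaf $G=\ker(E\to Q)(A)$ has discriminant $\Delta'=\Delta-4e-C^2$. This modification identifies $M_\Delta(V)$ with the space of pairs $(G,[\iota])$, where $G\in M^C_{\Delta'}$ and $\iota:Q(-A)\to G|_C$ is a subbundle.

By Lemma 2.1 (iii), we may fix $G|_C\cong V'$. The spaces $\operatorname{Hom}(Q(-A),G|_C)$ then form a vector bundle over $M_{\Delta'}(V')$, of rank at least $2e+C^2+2-2g$.

Fix $p\in C$. Our space is open in the set of lines $[\iota]$ with $\iota(p)\ne0$. That set is an affine bundle of rank at least $2e+C^2-2g$ over a projective bundle over $M_{\Delta'}(V')$. By induction and Lemma 2.1 (i), its pure homology, and that of our space, vanishes in degrees below
$$\bigl(d-4e-C^2-c_2\ell^2-g\Delta'/\ell\bigr)+2(2e+C^2-2g).$$
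Since $\Delta-\Delta'\ge4\ell$, this number is at least the bound in (5.6). This proves (5.6).

Finally, apply Lemma 2.1 (iii) to $E\mapsto E|_C$, and take $\ell=g+\lceil\Delta^{1/3}\rceil$. ∎

## 6. The generators of the homology

In this section we combine the preceding results. Call $d(\Delta)-i$ the *defect* of a class in $P_i(M_\Delta)$. The operator $\Gamma_t(\tau)$ increases the defect by exactly $\deg\tau$.

**Theorem 6.1.** *For $\Delta\geq1$, every class in $P_*(M_\Delta)$ of defect greater than $c\,\Delta^{2/3}$ lies in $R_*+\mathbb D$.*

*Proof.* Put $\mathbb S=R_*+\mathbb D$, and
$$\operatorname{gr}_t(\Delta)=(\mathbb F_t+\mathbb S)/(\mathbb F_{t+1}+\mathbb S).$$
These are the graded pieces of a finite filtration of $P_*(M_\Delta)/\mathbb S$. The piece $\operatorname{gr}_0(\Delta)$ is a quotient of $P_*(M_\Delta^C)$. By Proposition 5.5, it lives in defects at most $c_0(\Delta+1)^{2/3}$.

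Let $t\ge1$. By Lemma 4.3 (i), $\operatorname{gr}_t(\Delta)$ is spanned by the classes $\Gamma_t(\tau)z$. By Lemmas 4.3 (ii) and 4.4, we may change $z$ by an element of $\mathbb S+\mathbb F_{t+1}$. Lemma 4.3 (ii) and Proposition 4.6 then show that two kinds of classes suffice:

(A) $\Gamma_t(1)z$, where $z$ represents an element of $\operatorname{gr}_t(\Delta-4t)$;

(B) $\Gamma_t(\tau)z$, where $\deg\tau\le3N$ and $z$ represents an element of $\operatorname{gr}_{t'}(\Delta-4t)$ with $t'<t$.

Step (A) preserves the defect, and step (B) increases it by at most $3N$.

We iterate until we reach $\operatorname{gr}_0$. This produces a partition $t_1\ge t_2\ge\dots\ge t_s\ge1$ with $4\sum t_a\le\Delta$. Step (B) occurs once for each distinct part, and such a partition has at most $\sqrt{\Delta/2}$ distinct parts. Hence $P_*(M_\Delta)/\mathbb S$ lives in defects at most
$$c_0(\Delta+1)^{2/3}+3N\sqrt{\Delta/2}.$$
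This proves the theorem, which is a restatement of Theorem 1.2. ∎

*Proof of Corollary 1.3.* (i) The map $\pi_*$ is onto on pure homology, so it suffices to show that $\pi_*\mathfrak q_k=0$. Let $r$ be the projection to $M_{\Delta-4k}$ of the correspondence defining $\mathfrak q_k$. It is proper. By Lemma 2.3 (i), the map from the correspondence to $U_\Delta$ factors through $r$.

Virtual pull-back to the correspondence, followed by $r_*$, is the cap product with a class in $H^{2-4k}(M_{\Delta-4k})$. This group is zero.

(ii) A trace-free map $E'\to E'\otimes K$ preserves subsheaves of every finite colength. So all the spaces $M_{\Delta-4k}$ are unobstructed, and hence smooth of the expected dimension. The count in Lemma 2.3 shows that $\pi$ is semismall and birational. Thus $IC(U_\Delta)$ is a canonical direct summand of the perverse sheaf $R\pi_*\mathbb Q[d]$ [dCM].

Let the point in the definition of $\mathfrak q_k$ move in $X$. We obtain a cycle on
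$$(M_{\Delta-4k}\times X)\times_{U_\Delta}M_\Delta$$
of dimension $d-2k+1$, which is half the sum of the dimensions of the two factors. It defines a morphism of perverse sheaves on $U_\Delta$ whose source is supported on the boundary. Its component in $IC(U_\Delta)$ is therefore zero. So the projection $H^*(M_\Delta)\to IH^*(U_\Delta)$ annihilates $\mathbb D$.

The first assertion now follows from Theorem 6.1 and Poincaré duality. Up to Tate twists, the tautological subspace is a quotient of a sum of tensor powers of $H^*(X)$. This gives the second assertion above the middle degree, and the hard Lefschetz theorem gives it below. ∎
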